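# Ricci flow from three-dimensional RCD spaces: existence, uniqueness and smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every uniformly non-collapsed RCD(K,3) space that is a topological manifold is the initial datum of a smooth Ricci flow with Ricci curvature bounded below. The flow is unique, and it depends continuously on the space in the Gromov–Hausdorff topology. This gives an intrinsic characterization of compact non-collapsed three-dimensional Ricci limit spaces. It also shows that three-dimensional Alexandrov spaces that are closed manifolds can be smoothed.

## 1. Introduction

Gigli and Mantegazza [GM] considered the problem of running Ricci flow from a space with a synthetic lower Ricci bound. They noted that existence and uniqueness were unknown and, following Sturm, related this to the lack of a stability theorem under Gromov–Hausdorff convergence. They constructed a substitute flow, tangent to Ricci flow, which need not smooth singularities [EJ]. We solve the original problem for non-collapsed spaces of dimension three.

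**Theorem A.** For each $v>0$ there are $T,C>0$ with the following property. Let $(X,d,\mathcal H^3)$ be an RCD$(K,3)$ space with $|K|\le1$ and $\mathcal H^3(B(x,1))\ge v$ for all $x$. Suppose that $X$ is a topological manifold without boundary.

1. **Existence.** $X$ carries a smooth structure and a complete Ricci flow $g(t)$, $0<t\le T$, with
$$|\mathrm{Rm}|\le C/t,\qquad d-C\sqrt t\le d_{g(t)}\le e^{Ct}d .$$
Moreover $\mathrm{Ric}\ge K$ if $K\ge0$, and $\mathrm{Ric}\ge CK$ if $K<0$.
2. **Uniqueness.** Let $(\tilde M^3,\tilde g(t))$ be a complete Ricci flow with Ricci curvature bounded below, whose distances converge locally uniformly to a metric $\tilde d$ as $t\downarrow0$. Every isometry $\Phi:(X,d)\to(\tilde M,\tilde d)$ is smooth, and $\Phi^*\tilde g(t)=g(t)$ while both flows are defined.
3. **Stability.** If such spaces $X_i$ converge to $X$ in the pointed Gromov–Hausdorff sense, their flows converge smoothly, in the pointed sense, to the flow of $X$.
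4. **Sectional curvature.** If $X$ has curvature $\ge\kappa$ in Alexandrov's sense, with $|\kappa|\le1$, then $\sec g(t)\ge\kappa$ if $\kappa\ge0$, and $\sec g(t)\ge C\kappa$ if $\kappa<0$.

**Theorem B.** Let $X$ be a compact metric space.

1. $X$ is a non-collapsed limit of closed Riemannian 3-manifolds with $\mathrm{Ric}\ge K$ if and only if $(X,d,\mathcal H^3)$ is RCD$(K,3)$ and $X$ is a closed topological manifold.
2. If $X$ is a closed topological 3-manifold with Alexandrov curvature $\ge\kappa$, it is a limit of smooth metrics on $X$ with a uniform lower sectional curvature bound. For $\kappa\ge0$ the bound can be taken to be $\kappa$.

**Previous results.** Richard [Ri] treated Alexandrov surfaces. In dimension three, Simon [Si], Hochard [Ho] and Simon–Topping [ST] constructed flows from spaces *already known* to be limits of smooth manifolds. Flows were also known from positively curved cones [De] and from nonnegatively curved polyhedral spaces [LMPS, BC]. Bruè–Pigati–Semola [BPS] determined which non-collapsed RCD$(K,3)$ spaces are topological manifolds. They record as open whether $Z^3$ is a three-dimensional Ricci limit whenever $\mathbb R^{n-3}\times Z$ is a non-collapsed Ricci limit. With their Theorem 1.7, Theorem B answers this for compact $Z$.

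Uniqueness was proved by Flower [Fl] for Reifenberg initial data under a lower sectional bound. Flower–Lee–Schulze [FLS] proved it for flows with $\sec\ge0$, and, under PIC2-type hypotheses, for compact data that are smooth off a closed null set. Chan–Lavoyer–Lee [CLL] proved stability under $L^\infty$ perturbations of the metric tensor. To my knowledge, A(2) and A(3) are new even for Ricci limit spaces.

**Method.** We glue local models into a smooth approximation of $X$ at a tiny scale $r$ and run Ricci flow. Initially we know only $\mathrm{Ric}\ge-\varepsilon/r^2$. In almost flat regions we linearize the Bochner inequality of $X$ along the flow. This shows that the negative part of Ric is much smaller than the nearby curvature (§6). A weighted integral argument turns that relative bound into a true lower bound (§3, §7). Uniqueness (§4) is proved first, because the gluing (§5) needs it.

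## 2. Conventions and quoted results

All manifolds are three-dimensional. Write $m=\mathcal H^3$, and $\|f\|_{x,\rho}$ for the $L^2$ mean of $f$ over $B(x,\rho)$. After changing $v$, our spaces belong to the class $\mathcal X$ of RCD$(K,3)$ spaces with $|K|\le1$ and $m(B(x,\rho))\ge v\rho^3$ for $\rho\le1$. This class is invariant under magnification.

A metric has *bounded geometry at scale $\rho$* at a point if the $\rho$-ball there is relatively compact and satisfies $\mathrm{inj}\ge c\rho$ and $|\nabla^j\mathrm{Rm}|\le C_j\rho^{-2-j}$ for all $j$. For a flow we write $d_t,B_t,dV_t$. A complete flow on $(0,T]$ is *admissible* if Ric is bounded below and $g(t)$ has bounded geometry at scale $\sqrt t$.

Constants depend only on $v$, or on the stated geometric bounds, unless indicated. The symbol $\Psi(\varepsilon)$ denotes a quantity tending to $0$ with $\varepsilon$. All $C^k$ norms are taken at the relevant scale. Euclidean balls about the origin are written $\mathbb B_\rho$.

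We use Shi's existence theorem and derivative estimates, Hamilton's compactness theorem and strong maximum principle, bounded-curvature uniqueness [CZ], and the following results.

**(Q1)** Spaces in $\mathcal X$ satisfy the Bishop–Gromov, Poincaré and Bochner inequalities, the Sobolev-to-Lipschitz property, and interior gradient and Hessian estimates for harmonic functions [AGS, EKS, Ji, Gi]. The pointed class is compact, volume is continuous, and balls of almost maximal volume are almost Euclidean. Tangent cones are metric cones and are Euclidean almost everywhere [DG].

**(Q2)** For $u:B(x,\rho)\to\mathbb R^3$ put $A_u=(\langle\nabla u^j,\nabla u^k\rangle)$, and define
$$\beta(x,\rho)=\min\Big\{1,\ \inf_{u\text{ harmonic}}\big(\|A_u-\mathrm{Id}\|_{x,\rho}+\rho\|\mathrm{Hess}\,u\|_{x,\rho}\big)\Big\}.$$
Suppose $|K|\rho^2$ is small. If a much larger concentric ball is almost Euclidean, then $\beta(x,\rho)$ is small. Conversely, a harmonic $u$ with $\|A_u-\mathrm{Id}\|_{x,\rho}$ small is, on $B(x,\rho/2)$, an open embedding with distortion small compared to $\rho$ [CJN, BNS, HP].

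**(Q3)** The cross-sections of tangent cones are Alexandrov surfaces of curvature $\ge1$ [Ke, LyS]. They are spheres if $X$ is a manifold without boundary [BPS, Theorem 1.8].

**(Q4)** [Si, ST] A complete flow with $\mathrm{Ric}\ge-1$ and $\mathrm{Vol}\,B_0(x,1)\ge v$ satisfies $|\mathrm{Rm}|(x,t)\le C/t$ and $\mathrm{inj}_{g(t)}(x)\ge c\sqrt t$ for $t\le c$. A complete metric with $\mathrm{Ric}\ge0$ and Euclidean volume growth has an immortal flow with these bounds and with $\mathrm{Ric}\ge0$. An admissible flow with $\mathrm{Ric}\ge-k$ has an *initial space* $(M,d_0)$, with the manifold topology, and
$$d_0-C\sqrt t\le d_t\le e^{kt}d_0 .$$

**(Q5)** [FLS, Theorem 1.1] Suppose two complete flows on $(0,T]$ have $\sec\ge0$ and $|\mathrm{Rm}|\le C/t$. Then every isometry between their initial spaces is a smooth isometry at each positive time.

**(Q6)** [CN] In a unit ball of a non-collapsed Ricci limit, the points $y$ for which no ball $B(y,\sigma)$, $\rho\le\sigma\le1$, is $\eta\sigma$-close to a Euclidean ball have measure at most $C(\eta)\rho^{1/2}$.

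## 3. Obtaining a lower curvature bound from time zero

Let $\lambda_1\le\lambda_2\le\lambda_3$ be twice the principal sectional curvatures. Thus $R=\sum\lambda_i$, and $\lambda_1+\lambda_2$ is twice the least Ricci eigenvalue. Put
$$Q(x,t)=\sup_{y\in M,\ 2t\le s\le1}(t/s)^n\,e^{-n\,d_s(x,y)/\sqrt s}\,\big(1+|\mathrm{Rm}|(y,s)\big).$$
The large constant $n$ and the small constant $\eta_0$ below depend only on the bounded geometry constants.

**Lemma 3.1.** Let $g(t)$, $0<t\le1$, be a complete flow with bounded geometry at scale $\sqrt t$ and $\mathrm{Ric}\ge-1/(10t)$. Let $S$ be $\lambda_1+\lambda_2$ or $\lambda_1$, and put $\ell=(2K-S)_+$, where $|K|\le1$. Assume:

**(H)** For each $\eta>0$ there is $\varepsilon_\eta>0$ such that $\ell\le\eta Q$ wherever $tQ\le\varepsilon_\eta$.

Assume also that either Ric is bounded below, or $S=\lambda_1+\lambda_2$ and $t\ell\le\eta_0\varepsilon_{\eta_0}$ for small $t$.

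Then $S\ge2K$ if $K\ge0$. If $K<0$, then for $t\le1/8$,
$$S\ge-k(t)(1+tR),\qquad k(t)=\frac{2|K|}{1-4|K|t}.\tag{3.1}$$

*Proof.* We use duality, in the spirit of [BCW], for the operator $\mathcal L=\partial_t-\Delta-\lambda_3$. Hamilton's system $\dot\lambda_1=\lambda_1^2+\lambda_2\lambda_3$, etc., gives
$$\mathcal LR=\lambda_1^2+\lambda_1\lambda_2+\lambda_2^2,\qquad \mathcal LS\ge0\tag{3.2}$$
in the sense of distributions. For $S=\lambda_1+\lambda_2$ the reaction term is $\lambda_1^2+\lambda_2^2$. For $S=\lambda_1$ it is $\lambda_1^2+\lambda_3(\lambda_2-\lambda_1)$, which is nonnegative also when $\lambda_3<0$.

*The weight.* Solve
$$-\partial_tG=\Delta G-(\lambda_1+\lambda_2)G$$
backwards from $G(1)=e^{-\Lambda\varrho}$. Here $\varrho$ is a smoothed distance function and $\Lambda$ exceeds the volume growth rate. Exponential decay persists on compact time intervals and justifies
$$\frac d{dt}\int Gw\,dV_t=\int G\,\mathcal Lw\,dV_t .$$

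Let $N(t)=\sup|\nabla\log G|$. Bochner's formula and the maximum principle, applied after smoothing the Lipschitz potential, give $-N'\le N/(5t)+Ct^{-3/2}$. Hence $|\nabla\log G|\le C/\sqrt t$. Barriers built from smoothed distance functions then give $|\log G(x,t)-\log G(x,t')|\le C$ for $t'\in[t/2,t]$. Consequently, for $t\le s$,
$$G(x,t)\,dV_t(x)\le C(s/t)^Ce^{Cd_s(x,y)/\sqrt s}\,G(y,s)\,dV_s(x).$$
The mean value inequality for $|\mathrm{Rm}|$ gives
$$Q(x,t)\le C_n\int_t^1(t/s)^ns^{-3/2}\int e^{-cn\,d_s(x,y)/\sqrt s}(1+|\mathrm{Rm}|)\,dV_s(y)\,\frac{ds}s .$$
Put $\mu(t)=\int G(1+|\mathrm{Rm}|)\,dV_t$. For $n$ large, the last two inequalities imply
$$\int GQ\,dV_t\le C\sup_{[t,1]}\mu.\tag{3.3}$$

*The function $\mu$ is bounded.* By (3.2), $\int GR$ is nondecreasing, and $|\frac d{dt}\int G|\le C\mu$. In the first alternative, $|\mathrm{Rm}|\le CR+C$. In the second, $|\mathrm{Rm}|\le CR+C+C\ell$, and $\ell\le\eta_0Q$ everywhere for small $t$. In both cases, if $\eta_0$ is small,
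$$\mu(t)\le C\mu(1)+C\int_t^1\mu+\tfrac12\sup_{[t,1]}\mu$$
for small $t$. Gronwall's lemma bounds $\mu$.

*Conclusion.* Now (3.2) gives $\int_0^1\!\int G\ell^2<\infty$, so $\liminf_{t\to0}t\int G\ell^2=0$. By (H),
$$\ell\le\eta Q+\frac{t\ell^2}{\eta\varepsilon_\eta}$$
everywhere. Using (3.3) and letting $\eta\to0$, we obtain $\liminf_{t\to0}\int G\ell=0$.

For $K\le0$ put $Z=S+k(1+tR)$. We have $\mathcal L(1+tR)\ge\lambda_1+\lambda_2$, $k'=2k^2$ and $1+tR\ge0$. Hence $\mathcal LZ\ge-2kZ_-$. Since $Z_-\le\ell+Ct|\mathrm{Rm}|$, the integral $\int GZ_-$ tends to zero along a sequence $t\to0$. Gronwall's lemma gives $Z_-=0$.

For $K>0$, the same argument with $k=0$ gives $S\ge0$. Then $\mathcal L(S-2K)\ge2K\lambda_3\ge0$, and we repeat it with $Z=S-2K$. ∎

We will verify (H) by linearization. The linearized Ricci operator of $\mathbb R^3$ is
$$2\mathcal R(h)_{jk}=-\Delta h_{jk}+\partial_j\partial_lh_{kl}+\partial_k\partial_lh_{jl}-\partial_j\partial_k\mathrm{tr}\,h .$$

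**Lemma 3.2.** Let $h\in C([0,1],L^1(\mathbb B_{1/8}))$ have norm at most $C$, be smooth for $s>0$, and solve $\partial_sh=-2\mathcal R(h)$. Let $P$ be a linear combination of components of $\mathcal R(h)$ with bounded constant coefficients. Suppose $P|_{s=0}\ge\bar K$ as a distribution, where $|\bar K|\le1$.

There is an absolute $b>0$ such that, for $\theta\le b^2$, we have $P(0,\theta)\ge\bar K-Ce^{-b/\theta}$, and the function
$$y\mapsto\sup_{|y'-y|\le10\sqrt\theta}\big(\theta|P|+\theta^{3/2}|\nabla P|\big)(y',\theta)$$
has $L^2(\mathbb B_{1/32})$ norm at most $C\theta^{1/4}$.

*Proof.* By the linearized Bianchi identity, $P$ solves the heat equation. Its initial value is bounded below and bounded in $W^{-2,1}$, so it is a measure with locally bounded mass. Take a cutoff $\chi$ equal to $1$ on $\mathbb B_{1/10}$. Duhamel's formula for $\chi P$ gives
$$P(\theta)=e^{\theta\Delta}(\chi P(0))+O(e^{-b/\theta})\quad\text{in }C^1(\mathbb B_{1/16}).$$
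Both claims follow, since the Gaussian is positive and has $L^2$ norm $C\theta^{-3/4}$. ∎

## 4. Sectional curvature and uniqueness

**Lemma 4.1.** Let $g$ be admissible on $(0,1]$, with $\mathrm{Ric}\ge-k$ and $0\le k\le1$.

(a) If $\varepsilon=k+\sup_{B_1(x,10)}|\mathrm{Rm}(1)|$ is small, then $s|\mathrm{Rm}(s)|\le\Psi(\varepsilon)$ on $B_1(x,10)$, and
$$\int_{B_1(x,2)}|\mathrm{Rm}|\,dV_s\le C\varepsilon s^{-1/4}.$$

(b) In general, $\int_{B_1(x,1)}s|\mathrm{Rm}|\,dV_s\le Cs^{1/8}$.

*Proof.* (a) Any limit with $\varepsilon\to0$ is flat, by the strong maximum principle. Volume convergence and Bishop–Gromov then make all small balls of the initial space almost Euclidean. A blow-up at any smaller scale therefore has $\mathrm{Ric}\ge0$ and asymptotic volume ratio $1$, so it is flat. This proves the first claim.

The function $w=R+3k\ge0$ is a supersolution of the heat equation, and $|\mathrm{Rm}|\le C(w+k)$. Fix $\Lambda$. For $\varepsilon$ small, the flow on $[s/\Lambda,s]$ is almost static and flat. The Dirichlet heat kernel of a ball of radius $\sqrt s$, started at its center, thus retains a definite mass. For $s/\Lambda\le s'\le s$ this gives
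$$\int_{B_1(x,\sigma)}w\,dV_{s'}\le C_0\int_{B_1(x,\sigma+2\sqrt s)}w\,dV_s ,$$
with $C_0\ge2$ independent of $\Lambda$. Take $\Lambda=C_0^4$ and iterate.

(b) Put $\rho=s^{1/4}$. By (Q6) and Bishop–Gromov, part (a) applies at scale $\rho$ outside a set of measure $C\rho^{1/2}$. On that set use $s|\mathrm{Rm}|\le C$ and $dV_s\le C\,d\mathcal H^3_{d_0}$. The total is at most $C(s/\rho^2)^{3/4}+C\rho^{1/2}$. ∎

**Proposition 4.2.** Let $g$ be admissible on $(0,1]$, with $\mathrm{Ric}\ge-1/10$. If its initial space has Alexandrov curvature $\ge\kappa$, where $|\kappa|\le1$, then the conclusion of Lemma 3.1 holds with $S=\lambda_1$ and $K=\kappa$.

*Proof.* Put $\varepsilon=\rho^2\big(1+\sup_{B_{\rho^2}(x,10\rho)}|\mathrm{Rm}(\rho^2)|\big)$. Then $\varepsilon\le C\theta^{-n}\rho^2Q(x,\theta\rho^2)$. To verify (H), it suffices to show that, for each small fixed $\theta$,
$$\rho^2\ell(x,\theta\rho^2)\le Ce^{-b/\theta}\varepsilon$$
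once $\varepsilon$ is small enough.

Take a sequence with $\varepsilon\to0$ and $\kappa\rho^2/\varepsilon\to\bar\kappa$. Rescale to $\rho=1$ and use normal coordinates for $g(1)$. Lemma 4.1(a) gives
$$\|g(s)-g(s')\|_{L^1(\mathbb B_1)}\le C\varepsilon\sqrt s\qquad(s'<s).$$
With interior estimates, this shows that $(g-g_{\rm euc})/\varepsilon$ subconverges to a solution $h$ as in Lemma 3.2.

Define
$$\mathcal Ih(y,z)=\int_0^1h_{y+\tau(z-y)}(z-y,z-y)\,d\tau .$$
This operator is bounded from $L^1$ to $L^1(dy\,dz)$. Testing with straight segments bounds $d_0$ above. For fixed $s>0$ we also have $d_0\ge e^{-C\varepsilon s}d_s$ and $d_s^2=|y-z|^2+\varepsilon\mathcal Ih(s)+o(\varepsilon)$. Letting $s\to0$ after $\varepsilon\to0$ gives
$$\varepsilon^{-1}\big(d_0^2(y,z)-|y-z|^2\big)\to\mathcal Ih(0)\quad\text{in }L^1(\mathbb B_{1/4}^2).$$

Let $p=\sum_{i=1}^4\alpha_ix_i$ be an interior point of a Euclidean simplex. The Lang–Schroeder inequality [LaS] gives
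$$\sum\alpha_i\alpha_j\,d_0(p,x_i)\,d_0(p,x_j)\cos\tilde\angle(x_ipx_j)\ge0,$$
where $\tilde\angle$ is the comparison angle. Write the comparison metric of constant curvature as $g_{\rm euc}+\varepsilon h^*+o(\varepsilon)$. For that metric the same expression equals $|\sum\alpha_i\exp_p^{-1}x_i|^2=O(\varepsilon^2)$. Subtract and divide by $\varepsilon$. With $k=h(0)-h^*$, we obtain for almost every configuration
$$\sum\alpha_i\alpha_j\big[\mathcal Ik(p,x_i)+\mathcal Ik(p,x_j)-\mathcal Ik(x_i,x_j)\big]\ge0 .$$

By translation invariance this holds for mollifications of $k$, and then for all configurations, including planar ones. For smooth $k$ and $x_i=p+\tau w_i$, the left side is
$$\frac{\tau^4}3\sum\alpha_i\alpha_j\,\mathrm{sec}'_k(w_i,w_j)\,|w_i\wedge w_j|^2+O(\tau^5),$$
where $\mathrm{sec}'_k$ is the linearized sectional curvature. Hence $\mathrm{sec}'_{h(0)}\ge\bar\kappa$ on every fixed plane, as a distribution. In dimension three this quantity is a linear combination of components of $\mathcal R(h)$. Lemma 3.2 gives the required estimate. ∎

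For a Borel map $f:U\subset M\to\tilde M$ between two flows, define its distortion
$$D_f(x,t)=t^{-1/2}\sup_{y\in B_t(x,\sqrt t),\ z\in U}\big|\min\{\tilde d_t(fy,fz),\sqrt t\}-\min\{d_t(y,z),\sqrt t\}\big| .$$

We use the following smoothing fact.

**(S)** Suppose both metrics have bounded geometry at scale $\sqrt t$ and $D_f(\cdot,t)$ is uniformly small. Then, away from $\partial U$, there is a smooth embedding $\phi$ with bounded derivatives such that, at each $x$, both $\tilde d_t(\phi,f)/\sqrt t$ and each derivative of $\phi^*\tilde g-g$ are $\Psi(D_f(x,t))$.

To see this, take $t=1$ and a bump function $\zeta$ supported below the injectivity radius. Let $\phi(x)$ minimize, near $f(x)$, the function
$$q\mapsto\int\zeta(d(x,z))\big(\tilde d^2(q,fz)-d^2(x,z)\big)^2\,dV(z).$$
When $f$ is an isometry, this has a nondegenerate minimum at $f(x)$. Compactness and the implicit function theorem give (S).

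**Proposition 4.3.** There is $\delta_s>0$ such that for each $\eta>0$ there are $L,\delta>0$ with the following property.

Let $g$ be admissible on $(0,1]$, with $\mathrm{Ric}\ge-1/10$. Let $\tilde g$ be a flow on $[t_0,1]$, possibly incomplete and on shrinking domains, with $\widetilde{\mathrm{Ric}}\ge-1/(10t)$. Suppose $\tilde g(t)$ has bounded geometry at scale $\sqrt t$ along the image of $f:B_1(p,L)\to\tilde M$, and
$$D_f(\cdot,t_0)\le\delta_s,\qquad\int D_f(\cdot,t_0)\,dV_{t_0}\le\delta .$$
Then on $B_1(p,1/\eta)$ there is an embedding $\phi$ with $\tilde d_1(\phi,f)\le\eta$ and $\|\phi^*\tilde g(1)-g(1)\|_{C^{\lceil1/\eta\rceil}}\le\eta$.

*Proof.* Smooth $f$ at time $t_0$ by (S). Evolve the inverse embedding by the harmonic map heat flow $\chi_t$ from $\tilde g(t)$ to $g(t)$. Then $h=(\chi_t)_*\tilde g-g$ solves the Ricci–DeTurck equation
$$\partial_th=\Delta_Lh+\nabla(h*\nabla h)+\nabla h*\nabla h+\mathrm{Rm}*h*h .$$

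*An a priori estimate.* In an eigenbasis of $h$ we have the identity (see also [CLL, §2])
$$R|h|^2-2\mathrm{Rm}(h,h)=\sum_i\mathrm{Ric}_{ii}(\mathrm{tr}\,h-2h_{ii})^2\ge-C|h|^2 .$$
Suppose $|h|\le\varepsilon_1$ on $B_1(x,\Lambda)\times[t_0,1]$. For $1<q<2$ put
$$\zeta=(e^{-d_1(x,\cdot)}-e^{-\Lambda})_+,\qquad I(t)=\int\zeta^2|h|^q\,dV_t .$$
Integration by parts produces the good term $-q(q-1)\int\zeta^2|h|^{q-2}|\nabla h|^2$. It absorbs the nonlinear gradient terms if $\varepsilon_1\ll q-1$. Since $\partial_tdV_t=-R\,dV_t$, we get
$$I'\le\int\zeta^2|h|^q\big((q-1)R+C\varepsilon_1|\mathrm{Rm}|+C\big)+C_q\int|\nabla\zeta|^2|h|^q .$$
Fix $q-1$ and $\varepsilon_1$ small. The curvature bound and Lemma 4.1(b) yield
$$I'\le CI+\Psi(1/\Lambda)+\min\{I/(16t),\ Ct^{-7/8}\}.$$
Use the second entry of the minimum for $t\le I(t_0)^8$, and the first afterwards. This gives
$$I(t)\le C\,I(t_0)^{1/2}+\Psi(1/\Lambda).\tag{4.1}$$

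*Continuation.* Put $t_j=(1+c)^jt_0$, with $c=c(\varepsilon_1)$ small. Suppose $h(t_j)$ is sufficiently small in $C^3$. Short-time existence for the Dirichlet problem continues $\chi_t$ to time $t_{j+1}$, on a slightly smaller domain, as an embedding with $|h|\le\varepsilon_1$.

Apply (4.1), rescaled so that $t_{j+1}=1$. We have $I(t_0)\le\Psi(\delta_s)$. For $\Lambda$ large and $\delta_s$ small, interior estimates and interpolation restore the $C^3$ smallness at time $t_{j+1}$. This costs a boundary layer of width $C\Lambda\sqrt{t_{j+1}}$. The losses form a geometric series, so we reach time $1$ on $B_1(p,L-C)$.

*Conclusion.* Apply (4.1) at $p$ with $\Lambda$ very large, then $L$ large and $\delta$ small. By (S), $I(t_0)$ is as small as we wish. Thus $h$ is arbitrarily small in any $C^k$ on a given ball, for $t$ above any given positive threshold.

The speed of $\chi_t$ is at most $C|\nabla h|\le Ct^{-1/2}$, so its total displacement is also arbitrarily small. The initial smoothing moved $f$ by at most $t_0^{2/5}\Psi(D_f)$ in $\tilde d_1$. This is small because $D_f\le\min\{\delta_s,C\delta t_0^{-3/2}\}$. Take $\phi=\chi_1^{-1}$. ∎

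**Theorem 4.4.** An isometry $f$ between the initial spaces of two admissible flows is a smooth isometry at every common positive time.

*Proof.* By [CZ] it suffices to consider small times. Blow up both flows at a fixed point $x$. The limits have the same tangent cone as initial space. By (Q3) and Proposition 4.2, both have $\sec\ge0$. By (Q5), the limit of $f$ is an isometry at positive times. Hence, for all $x$ and $\Lambda$,
$$\sup_{B_0(x,\Lambda\sqrt t)}D_f(\cdot,t)\to0\qquad(t\to0).\tag{4.2}$$
By dominated convergence, $\int D_f(\cdot,t_0)\,dV_{t_0}\to0$ on bounded sets.

Suppose $D_f(p,t)>\eta$, where $0<\eta\le\delta_s$. Proposition 4.3, rescaled, shows that for every sufficiently small $t_0$, some point within distance $C(\eta)\sqrt t$ of $p$ has $D_f(\cdot,t_0)>\delta_s$.

Iterating, we find $(x_j,t_j)$ with $D_f(x_j,t_j)>\eta$, $t_{j+1}\le t_j/4$ and $d_0(x_j,x_{j+1})\le C\sqrt{t_j}$. The points converge to some $x$ with $d_0(x,x_j)\le C\sqrt{t_j}$. This contradicts (4.2). So $D_f\equiv0$, and $f$ is a Riemannian isometry at each time. ∎

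## 5. The initial approximation

A *model* is a flow $(N,\bar g(t))$, $0<t<\infty$, that is admissible, has $\mathrm{Ric}\ge0$, and satisfies $\mathcal H^3(B_0(x,\rho))\ge v\rho^3$ for all $x,\rho$. By (Q4), pointed models form a compact, scale-invariant class. Compactness and Theorem 4.4 give:

**(C)** A pointed $\delta$-Gromov–Hausdorff approximation between the initial spaces of two models is a $\Psi(\delta)$-approximation between their time-one slices.

A *$\delta$-approximation at $(x,\rho)$* is a Borel map $f$ from $B(x,\rho/\delta)\subset X$ to the initial space of a model, with distortion at most $\delta\rho$ and with image $\delta\rho$-dense in $B_0(fx,\rho/\delta)$. If one exists, $x$ is *$\delta$-good at scale $\rho$*.

**Lemma 5.1.** There is $\varepsilon>0$ with the following property. If $\rho\le1/4$ and $\beta(y,\sigma)\le\varepsilon$ whenever $d(x,y)+\sigma\le4\rho$, then $\|\beta(\cdot,r)\|_{x,\rho}^2\le Cr/\rho$ for all $r>0$.

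*Proof.* Let $\Theta$ be the supremum of $\sigma^{-2}\int_{B(y,\sigma)}\beta(\cdot,r)^2$ over balls with $d(x,y)+4\sigma\le4\rho$. Balls with $\sigma\le100r$ contribute at most $Cr$.

For a larger ball, choose $u$ realizing $\beta(y,4\sigma)$. Call $z\in B(y,\sigma)$ *bad* if
$$\int_{B(z,s)}|\mathrm{Hess}\,u|^2>\varepsilon s^2/\sigma\quad\text{for some }s\le\sigma .$$
By Vitali's lemma, the bad points are covered by balls $B(z_j,5s_j)$ with $\sum s_j^2\le C\varepsilon\sigma^2$. They contribute at most $C\varepsilon\Theta$.

At any other point $z$, the Poincaré inequality and a telescoping sum show that the mean $\bar A$ of $A_u$ over $B(z,r)$ is within $C\sqrt\varepsilon$ of $\mathrm{Id}$. Using the harmonic map $\bar A^{-1/2}u$, we get $\beta(z,r)\le Cr\|\mathrm{Hess}\,u\|_{z,2r}$. These points contribute at most $Cr^2/\sigma\le Cr$. Hence $\Theta\le Cr+C\varepsilon\Theta$. ∎

**Proposition 5.2.** For each small $\delta'>0$ there are $\Lambda_1,C_1$ with the following property. Let $X\in\mathcal X$, let $W\subset X$ be bounded, and let $r$ be sufficiently small. Suppose all points within $\Lambda_1r$ of $W$ are $\delta'$-good at scale $r$.

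Then there are a Riemannian manifold $(M,g)$ and a locally $C$-Lipschitz map $F$ from a neighborhood of $W$ to $M$, with the properties below. We state them in units where $r=1$, for $x\in W$. The constants $C$ do not depend on $\delta'$.

**(M0)** The metric $g$ has bounded geometry at $F(x)$, and $F^{-1}B_g(Fx,10)\subset B(x,C)$. Let $f$ be a $\delta$-approximation at $(x,1)$ with domain in $W$ and $\delta\le\delta'$, and let $f'$ be an approximate inverse. Then $F\circ f'$, as a map from the time-one slice of the model, has $D_{F\circ f'}\le\Psi(\delta')$ on $B_0(fx,1/(3\delta))$.

Put $\omega(x)=\min\{1,C_1\beta(x,\Lambda_1)\}$ and $B=B_g(Fx,5)$.

**(M1)** $|\mathrm{Rm}|+|\nabla\mathrm{Rm}|\le C\omega(x)$ on $B$.

**(M2)** For functions $\varphi$ and symmetric 2-tensors $\tau$ supported in $B$,
$$\Big|\int\varphi\circ F\,dm-\int\varphi\,dV\Big|\le C\omega(x)\|\varphi\|_{C^1},\qquad\Big|\int\mathrm{tr}\,F^*\tau\,dm-\int\mathrm{tr}\,\tau\,dV\Big|\le C\omega(x)\|\tau\|_{C^1}.$$

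**(M3)** For $\varphi\in C^2(B)$,
$$\big\||\nabla(\varphi\circ F)|^2-|\nabla\varphi|^2\circ F\big\|_{L^2(F^{-1}B)}\le C\omega(x)\|\nabla\varphi\|_\infty^2 .$$

**(M4)** For such $\varphi$, and $w\in W^{1,2}(X)$ supported in $F^{-1}B$,
$$\Big|\int\langle\nabla(\varphi\circ F),\nabla w\rangle\,dm\Big|\le C\big(\omega(x)\|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_\infty\big)\|\nabla w\|_{L^2}.$$

*Proof. Local pieces.* Fix $R_0$ much larger than $100$ and than the constant in $d_0-C\le d_1$ for models. Take a maximal $1$-separated net $\{x_i\}$ in a large neighborhood of $W$. Choose $\delta'$-approximations $f_i$ to models $N_i$. Give $N_i$ its time-one metric $g_i$, and put $p_i=f_i(x_i)$.

Call $i$ *Euclidean* if $\beta(x_i,\Lambda_1/2)\le\beta_1$. For $\Lambda_1$ large and $\beta_1$ small, (Q2) shows that a minimizing harmonic map $u_i$ is an injective $\delta'$-approximation. For these indices choose $N_i=\mathbb R^3$ and $f_i=u_i$.

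When $d(x_i,x_j)\le50R_0$, (C) and (S) give embeddings $\phi_{ji}:B(p_i,100R_0)\to N_j$ with bounded derivatives, such that
$$\phi_{ji}f_i\approx f_j,\qquad\phi_{ji}^*g_j\approx g_i,\qquad\phi_{kj}\phi_{ji}\approx\phi_{ki}.\tag{5.1}$$
The errors are $\Psi(\delta')$: in $C^0$ for the first relation, and in every $C^k$ for the others. The third relation follows from the first by interpolation. We take $\phi_{ii}=\mathrm{id}$.

For Euclidean indices we do better. Let $\beta$ be the largest of the relevant values $\beta(x_i,\Lambda_1/2)$. By Poincaré's inequality, the matrix $\langle\nabla u_j,\nabla u_i\rangle$ is $O(\beta)$-close in $L^2$ to a constant matrix $\mathsf O$. The tangent spaces have dimension three, so $\nabla u_j-\mathsf O\nabla u_i=O(\beta)$ in $L^2$, and $\mathsf O$ is $O(\beta)$-close to an orthogonal matrix. By the gradient estimate, we can take $\phi_{ji}$ to be a Euclidean isometry with $u_j-\phi_{ji}u_i=O(\beta)$ in Lipschitz norm. All errors in (5.1) are then $O(\beta)$, with constants depending on $\Lambda_1$.

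*Gluing.* We use the averaging construction of [KL, Appendix B]. Choose maps $J_i:N_i\to\mathbb R^{C}$ with bounded derivatives, supported in $B(p_i,2R_0)$, such that
$$|J_i(q)-J_i(q')|\ge c\min\{1,d(q,q')\}\quad\text{for }q\in B(p_i,R_0).$$
Cut-off normal coordinates about a net provide such maps. Let the first component of $J_i$ be a cutoff equal to $1$ on $B(p_i,R_0)$.

Put $\iota_i=(J_j\phi_{ji})_j$ on $B(p_i,20R_0)$, with zero blocks for distant $j$. These are uniformly bi-Lipschitz embeddings into one Euclidean space. By (5.1), their images $\Sigma_i$ are $C^k$-close on overlaps. Let $\pi_i$ be the nearest-point projection to $\Sigma_i$, and let $\Pi_i(z)$ be the projection onto the normal space at $\pi_iz$.

The first components of the blocks define a partition of unity $\chi_i$ near $\bigcup\Sigma_i$. Let $\Pi(z)$ be the spectral projection of $\sum\chi_i\Pi_i$ for the eigenvalues near $1$. In a small tubular neighborhood, and away from the edge of the net, define $M$ by
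$$\Pi(z)\sum_j\chi_j(z)(z-\pi_jz)=0 .$$
Near $\Sigma_i$, the left side is $C^k$-close to $z-\pi_iz$. It lies in a subspace close to the normal space, so it vanishes exactly when its normal component does. By the implicit function theorem, $M$ is a small normal graph over $\Sigma_i$. Put
$$\psi_i=\iota_i^{-1}\pi_i|_M,\qquad g=\sum\chi_i\,\psi_i^*g_i .$$

For non-Euclidean $j$, replace $J_jf_j$ by a $C$-Lipschitz map within $C\delta'$ of it, supported in $B(x_j,3R_0)$. Let $F$ be $(J_jf_j)_j$ followed by nearest-point projection to $M$. Then $g\approx\psi_i^*g_i$ and $\psi_iF\approx f_i$. The $i$-th block separates points near $x_i$ from points outside $B(x_i,3R_0)$. Together with (C), this proves (M0).

*Error estimates.* Each operation above is smooth, so its errors are bounded linearly by those in (5.1). Choose $C_1$ large. If $\omega(x)<1$, all nearby indices are Euclidean, and for $x_i$ nearest to $x$,
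$$(\psi_i)_*g=g_{\rm euc}+O(\omega(x))\ \text{in }C^3,\qquad\psi_iF=u_i+O(\omega(x))\ \text{in Lipschitz norm},$$
and $A_{u_i}=\mathrm{Id}+O(\omega(x))$ in $L^2$. Since $u_i$ is injective, the area formula [AK] says that it pushes $\sqrt{\det A_{u_i}}\,m$ to Lebesgue measure. This gives (M1)–(M3). For (M4), subtract the linear part of $\varphi\circ\psi_i^{-1}$ and use that $u_i$ is harmonic. If $\omega(x)=1$, all four estimates are immediate from (M0) and the Lipschitz bound. ∎

## 6. Linearizing the Bochner inequality

Consider a Ricci flow $g(t)$, $t\ge r^2$, on shrinking open subsets of $M$, with $g(r^2)$ and $F$ given by Proposition 5.2. It is *$\delta$-controlled at $(x,t)$* if there are a $\delta$-approximation $f$ at $(x,\sqrt t)$ and an embedding $\psi:B_{\bar g(t)}(fx,2\sqrt t/\delta)\to M$ such that
$$\|\psi^*g(t)-\bar g(t)\|_{C^{\lceil1/\delta\rceil}}\le\delta,\qquad d_t(\psi f,F)\le\delta\sqrt t .$$

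In this section the flow is $\delta_*$-controlled, with $\delta_*$ small, on $B(x,C\rho)\times[r^2,C\rho^2]$ for a large $C$. It then has bounded geometry at scale $\sqrt t$ and satisfies $\mathrm{Ric}\ge-\Psi(\delta_*)/t$ there. We record two consequences.

**Tracking points.** Suppose $q\in B_t(Fy,10\sqrt t)$. Pass successively from $t$ to $t/2,t/4,\dots$, using the density of the approximations. For each $s\in[r^2,t]$ we find
$$y_s\in B(y,C\sqrt t)\quad\text{with}\quad d_s(q,Fy_s)\le\Psi(\delta_*)\sqrt s.\tag{6.1}$$
Taking $s=r^2$ and using (M0) gives the first assertion below. The lower Ricci bound gives the second, for $d(y,y')\le\sqrt t$:
$$d_t(Fy,Fy')\le\sqrt t\ \Rightarrow\ d(y,y')\le C\sqrt t,\qquad d_t(Fy,Fy')\le Ct^{1/10}\big(d(y,y')+r\big)^{4/5}.\tag{6.2}$$

**Flat balls.** Put
$$a(y,s)=\sup_{B_s(Fy,10\sqrt s)}\big(s|\mathrm{Rm}|+s^{3/2}|\nabla\mathrm{Rm}|\big)(\cdot,s).$$
Call $(x,\rho)$ *$\varepsilon$-flat* if $a(x,\rho^2)$, $\rho$ and $\delta_*$ are all less than $\varepsilon$.

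A model is $\mathbb R^3$ if its scalar curvature vanishes somewhere, or if its initial space is $\mathbb R^3$. So compactness, volume convergence and Bishop–Gromov show that $\varepsilon$-flatness propagates to smaller scales. For $y\in B(x,100\rho)$ and $\sigma\le100\rho$, we have $\beta(y,\sigma)\le\Psi(\varepsilon)$. If also $\sigma\ge r$, then $a(y,\sigma^2)\le\Psi(\varepsilon)$, and $F:B(y,100\sigma)\to(M,g(\sigma^2))$ has distortion at most $\Psi(\varepsilon)\sigma$. In this case the points in (6.1) satisfy $d(y_s,y_t)\le\Psi(\varepsilon)\sqrt t$.

Let $\ell=(2K-\lambda_1-\lambda_2)_+$, and define the *excess*
$$E(x,\rho)^2=\int_{r^2}^{\rho^2}\Big(\frac{\rho^2}s\Big)^{1/8}\|a(s)\|_{x,\rho}^2\,\frac{ds}s+\Big(\frac\rho r\Big)^{1/4}\|\omega\|_{x,\rho}^2+\rho^4 .$$

**Lemma 6.1.** For each $\theta\le b^2$ there is $\varepsilon(\theta)>0$, independent of $\delta'$ and $\delta_*$, such that $E(x,\rho)+r/\rho\le\varepsilon(\theta)$ implies:

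(i) $\|a(\theta\rho^2)\|_{x,b\rho}\le C\theta^{1/4}E(x,\rho)$;

(ii) $\rho^2\ell(Fx,\theta\rho^2)\le Ce^{-b/\theta}E(x,\rho)$;

(iii) $|d_{\rho^2}(Fy,Fy')-d(y,y')|\le\theta\rho$ on $B(x,b\rho)$.

*Proof.* It suffices to prove these along a subsequence of any sequence with $E+r/\rho\to0$. Rescale to $\rho=1$. The rescaled Ricci bound satisfies $K/E\to\bar K\in[-1,1]$.

The derivative bounds imply $a(x,1)\to0$. Hence $s|\mathrm{Rm}|\le\gamma$ throughout the region, where $\gamma$ is as small as we wish if $\delta_*$ is small. Let $z=(z^1,z^2,z^3)$ be normal coordinates of $g(1)$ at $F(x)$. Then $s^{C\gamma}g(1)\le g(s)\le s^{-C\gamma}g(1)$.

*Step 1: the linearized flow.* By (6.1), each point of $\mathbb B_{3/4}$ lies in $B_s(Fy,\sqrt s)$ for a set of $y\in B(x,1)$ of measure at least $cs^{3/2}$. Fubini's theorem gives
$$\int_{\mathbb B_{3/4}}s^2|\mathrm{Rm}|^2\,dV_s\le C\|a(s)\|_{x,1}^2 .$$
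Interior estimates now give $g(s)=g_{\rm euc}+O(E)$ smoothly on compact subsets of $\mathbb B_{2/3}\times(0,1]$.

Let $\Phi$ be a smooth function of a positive matrix $g$, with derivative bounded polynomially in $g$ and $g^{-1}$. Integrating the flow equation and using Cauchy–Schwarz, we get for $r^2\le s'\le s$
$$\|\Phi(g(s))-\Phi(g(s'))\|_{L^2(dz)}\le C\int_{s'}^s\tau^{-C\gamma}\|a(\tau)\|_{x,1}\frac{d\tau}\tau\le Cs^{1/20}E.\tag{6.3}$$
We use only finitely many $\Phi$, and fix $\gamma$ accordingly.

Thus $(g(s)-g_{\rm euc})/E$ subconverges to a solution $h\in C([0,1],L^2)$ of $\partial_sh=-2\mathcal R(h)$. Write $g_0=g(r^2)$, $dV_0=dV_{r^2}$ and $h_0=h(0)$. Then
$$\big(\Phi(g_0)-\Phi(\mathrm{Id})\big)/E\to D\Phi(h_0)\quad\text{in }L^2(\mathbb B_{1/2}).\tag{6.4}$$

*Step 2: transfer to $X$.* Put $Y=z\circ F$ and $\Omega=B(x,1/4)$. In this step, derivatives on $M$ refer to $g_0$. We have $|\nabla z|\le Cr^{-C\gamma}$. Integrating $\partial_s\Gamma=g^{-1}*\nabla\mathrm{Ric}$ gives, for $y\in B(x,1/2)$,
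$$\sup_{B_{r^2}(Fy,5r)}|\nabla^2z|\le Cr^{-C\gamma}\Big(E+\int_{r^2}^1s^{-3/2}a(y,s)\,ds\Big).$$
Define
$$\hat\omega(y)=r^{-C\gamma}\Big(\omega(y)+r\sup_{B_{r^2}(Fy,5r)}|\nabla^2z|\Big).$$
By the definition of $E$, we have $\|\hat\omega\|_{L^2}\le Cr^{1/8-C\gamma}E=o(E)$.

In each ball of a maximal disjoint family of $r/2$-balls, choose a point $x_i$ where $\hat\omega^2$ is at most its mean. Then $\sum r^3\hat\omega(x_i)^2=o(E^2)$. Take a partition of unity $\chi_i$ on $M$ subordinate to the balls $B_{r^2}(Fx_i,3r)$. Summing (M2), we get for fixed $\phi\in C_c^\infty(\mathbb B_{1/8})$
$$\int\phi(Y)\,dm=\int\phi\,dV_0+o(E),\qquad\int\phi(Y)A_Y\,dm=\int\phi\,g_0^{-1}\,dV_0+o(E).\tag{6.5}$$
The matrix $g_0^{-1}$ oscillates by $O(\hat\omega(x_i))$ on the $i$-th ball. So (M3), and (6.4) for $\Phi=(g^{-1}-\mathrm{Id})(\det g)^{1/4}$, give
$$\|A_Y-\mathrm{Id}\|_{L^2(\Omega)}\le CE.\tag{6.6}$$

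We next show that $Y$ is almost harmonic:
$$\Big|\int\langle\nabla Y,\nabla w\rangle\,dm\Big|\le CE\|\nabla w\|_{L^2}\qquad\text{for }w\in W_0^{1,2}(\Omega).\tag{6.7}$$
Let $w_i$ be the mean of $w$ on $B(x_i,r)$, and put $\tilde w=\sum w_i\chi_i$. By Poincaré's inequality, $|\nabla\tilde w|+r|\nabla^2\tilde w|\le C\|\nabla w\|_{x_i,Cr}$ on the $i$-th ball. Decompose
$$w=\tilde w\circ F+\sum_i(\chi_i\circ F)(w-w_i).$$
Apply (M4) to each term of the sum, and (M2) to the tensors $\chi_i\,dz^j\,d\tilde w$. The total error is at most
$$C\sum r^3\hat\omega(x_i)\|\nabla w\|_{x_i,Cr}=o(E)\|\nabla w\|_{L^2}.$$
With $\mathsf a=\sqrt{\det g_0}\,g_0^{-1}$, the remaining term is
$$\int\langle\nabla z^j,\nabla\tilde w\rangle\,dV_0=\int(\mathsf a-\mathrm{Id})^{jk}\partial_k\tilde w\,dz .$$
Its absolute value is at most $\|\mathsf a^{1/2}-\mathsf a^{-1/2}\|_{L^2}\|\nabla\tilde w\|_{L^2(g_0)}$. By (6.4) this proves (6.7).

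*Step 3: harmonic replacement.* Let $u=Y+\xi$ be harmonic, with $\xi\in W_0^{1,2}(\Omega)$. By (6.7), $\|\xi\|_{W^{1,2}}\le CE$. The map $u$ is locally uniformly Lipschitz, and $A_u\to\mathrm{Id}$ in $L^2_{\rm loc}$. By (6.2), $\xi\to0$ locally uniformly. Now (Q2) gives (iii).

For $\phi\in C_c^\infty(\mathbb B_{1/8})$, the function $\phi(u)$ on $B(x,1/5)$ has compact support. We may interchange $\phi(u)$ and $\phi(Y)$ when testing sequences bounded in $L^1$. Pass to a weak limit $Y_*(\xi m)/E\rightharpoonup\bar\xi\,dz$. Harmonicity gives
$$\frac1E\int\phi(u)\langle\nabla\xi^j,\nabla u^k\rangle\,dm=-\frac1E\int\xi^j\,\partial_l\phi(u)A_u^{lk}\,dm\ \longrightarrow\ -\int\bar\xi^j\partial_k\phi\,dz.\tag{6.8}$$
The same limit holds with $\nabla Y^k$ in place of $\nabla u^k$, because $\int|\nabla\xi|^2=O(E^2)$.

Test $\Delta u^j=0$ against $\phi(Y)$. By (6.4), (6.5) and (6.8),
$$\Delta\bar\xi^j=\partial_k(h_0)_{jk}-\tfrac12\partial_j\mathrm{tr}\,h_0.\tag{6.9}$$
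The same three formulas show that $U=(|\nabla u^1|^2-1)/E$ satisfies
$$Y_*(Um)\rightharpoonup\bar U:=-(h_0)_{11}+2\partial_1\bar\xi^1 .$$
By (6.9), $\Delta\bar U=2\mathcal R(h_0)_{11}$.

*Step 4: Bochner's inequality.* For $\phi\ge0$ we have $\Delta(\phi(u))=\partial_j\partial_k\phi(u)A_u^{jk}$, which is bounded and has integral zero. Bochner's inequality on $X$ therefore reads
$$\int U\,\partial_j\partial_k\phi(u)A_u^{jk}\,dm\ge\frac{2K}E\int\phi(u)|\nabla u^1|^2\,dm .$$
By (6.6),
$$U=\frac{A_Y^{11}-1+2\langle\nabla\xi^1,\nabla u^1\rangle}E-\frac{|\nabla\xi^1|^2}E$$
is the sum of a term bounded in $L^2_{\rm loc}$ and a term tending to zero in $L^1$. So we may replace $A_u$ by $\mathrm{Id}$ in the limit, obtaining $\Delta\bar U\ge2\bar K$.

The direction $z^1$ was arbitrary, so $\mathcal R(h_0)\ge\bar K$. For $s>0$, $\mathrm{Ric}/E\to\mathcal R(h)$ smoothly, and Ric determines Rm. Lemma 3.2, with $Y_*m\rightharpoonup dz$, gives (i) and (ii). ∎

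The excess involves all earlier times. To control them, put
$$H(y,\sigma)=\sup_{r^2\le s\le\sigma^2}(\sigma^2/s)^{1/8}\|a(s)\|_{y,\sigma}.$$
Constants denoted $C'$ may depend on $\delta'$.

**Lemma 6.2.** There are $\eta\le4^{-n-2}$ and $\theta_0,\varepsilon_0>0$, depending only on $v$, with the following property. If $(x,\rho)$ is $\varepsilon_0$-flat, $\sigma\ge r$ and $d(x,y)+8\sigma\le50\rho$, then $H(y,\sigma)\le C'$ and
$$H(y,\sigma)\le\eta H(y,2\sigma)+C\,\mathcal T(y,\sigma)+C'(r/\sigma)^{1/4},\tag{6.10}$$
where $\mathcal T(y,\sigma)=\sigma^2+\sup_{B(y,\sigma)\times[\theta_0\sigma^2,\sigma^2]}a$.

*Proof.* Lemma 5.1 gives $\|\omega\|_{y,2\sigma}^2\le C'r/\sigma$. Hence, for $r\le\tau\le\sigma$, Fubini's theorem gives
$$\|E(\cdot,\tau)\|_{y,\sigma}\le C(\tau/\sigma)^{1/4}\big[H(y,2\sigma)+\sigma^2+C'(r/\sigma)^{1/4}\big].\tag{6.11}$$

Times $s\ge\theta_0\sigma^2$ are covered by $\mathcal T$. Write any other time as $s=\theta_0\tau^2$.

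Suppose first that $r/\tau\le\varepsilon(\theta_0)/2$. Then Lemma 6.1(i) holds at scale $\tau$ at every center in $B(y,\sigma)$. Indeed, where $E>\varepsilon(\theta_0)/2$, it follows from $a\le\Psi(\varepsilon_0)$, provided $\varepsilon_0$ is small in terms of $\theta_0$. Averaging over centers gives
$$\|a(s)\|_{y,\sigma}\le C\theta_0^{1/4}\|E(\cdot,\tau)\|_{y,\sigma}.\tag{6.12}$$
By (6.11), these times contribute to $H(y,\sigma)$ at most $C\theta_0^{1/8}$ times the bracket. Choose $\theta_0$ with $C\theta_0^{1/8}\le\eta$.

The remaining times satisfy $s\le Cr^2$. There $r^2|\mathrm{Rm}|+r^3|\nabla\mathrm{Rm}|$ is a bounded subsolution of $\partial_s-\Delta-Cr^{-2}$, with initial values bounded by (M1). Gaussian estimates give
$$\|a(s)\|_{y,\sigma}\le C(\|\omega\|_{y,2\sigma}+r/\sigma)\le C'(r/\sigma)^{1/2}.$$
This proves (6.10).

Let $H^*$ be the supremum of $H$ over the allowed balls. It is finite because $r>0$. Covering $B(y,2\sigma)$ by allowed balls of radius $\sigma/2$ gives $H(y,2\sigma)\le CH^*+C$. For $\eta$ small, (6.10) then gives $H^*\le\frac12H^*+C'$. ∎

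## 7. Limits of controlled flows

**Proposition 7.1.** There is $\delta_*=\delta_*(v)>0$ such that the following holds for each fixed small $\delta'$. Let $(X_i,x_i)\to(X,x)$ in $\mathcal X$, with $K_i\to K$. Consider flows as in §6 that are $\delta_*$-controlled on $B(x_i,R_i)\times[r_i^2,1]$, where $R_i\to\infty$ and $r_i\to0$.

Then a subsequence converges to an admissible flow satisfying the conclusion of Lemma 3.1 for $S=\lambda_1+\lambda_2$. The maps $F_i$ converge to an isometry from $X$ onto its initial space.

*Proof.* By (6.1) and Hamilton's theorem, there is a complete limit $(M,g(t))$, $0<t\le1$. It has bounded geometry at scale $\sqrt t$, and $\mathrm{Ric}\ge-\Psi(\delta_*)/t$. By (6.1) and (6.2), the maps converge to a continuous surjection $F:X\to M$. Subdividing geodesics gives
$$C^{-1}d(y,y')-C\sqrt t\le d_t(Fy,Fy')\le Cd(y,y')+C\sqrt t.\tag{7.1}$$
So $F$ is a homeomorphism, and we identify $X$ with $M$.

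Define $E$ and $H$ on the limit with $r=0$ and without the $\omega$ term. In flat regions, the bound $H\le C'$ makes the small-time tails of the excess uniformly small. Hence the excesses converge. Thus Lemma 6.1(ii) and (iii), with a smaller $\varepsilon(\theta)$, and (6.12) hold in the limit. Repeating the proof of Lemma 6.2 gives (6.10) without its last term. As $H^*$ is finite, absorption gives $H\le C$. *None of these constants now depends on $\delta'$.*

*The curvature bound.* Suppose $(x,\rho)$ is $\varepsilon_0$-flat. Let $j$ be the first integer for which $(x,2^j\rho)$ is not. Then $H(x,2^j\rho)\le C$ and $\mathcal T(x,2^j\rho)\ge\varepsilon_0^2$. Interior estimates give
$$\mathcal T(x,2^i\rho)\le C4^{i(n+1)}\rho^2Q(x,\theta_0\rho^2/4).$$
Iterating (6.10), we obtain
$$E(x,\rho)\le C\sum_{i=0}^j\eta^i\,\mathcal T(x,2^i\rho)\le C\rho^2Q(x,\theta_0\rho^2/4).\tag{7.2}$$

Let $t=\theta\rho^2$ with $\theta\le\theta_0/4$. If $tQ(x,t)$ is small enough in terms of $\theta$, then $(x,\rho)$ is flat, and (7.2) makes $E(x,\rho)$ small. Lemma 6.1(ii) gives
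$$\ell(x,t)\le Ce^{-b/\theta}\theta^{-n}Q(x,t).$$
This is (H), with $\varepsilon_\eta$ depending only on $\eta$ and $v$.

Since $t\ell\le\Psi(\delta_*)+2t$, we can fix $\delta_*$ so that the second alternative of Lemma 3.1 holds. That lemma gives the asserted curvature bound. In particular the flow is admissible.

*The initial space.* By (7.1), $d_0$ and $d$ are bi-Lipschitz equivalent. For $\delta_*$ small, every regular point of $X$ is the center of a flat ball. On such a ball, (6.11) gives $\sum_j\int E(y,2^{-j})^2\,dm<\infty$. So $E(y,2^{-j})\to0$ for almost every $y\in X$.

At such a point, Lemma 6.1(iii) gives $|d_{4^{-j}}-d|=o(2^{-j})$ on $B(y,b2^{-j})$. The rescaled flows converge to the flat model, so also $|d_{4^{-j}}-d_0|=o(2^{-j})$ there. Hence $d_0(y,y')/d(y,y')\to1$ as $y'\to y$.

Each distance function of one metric is therefore Lipschitz for the other, with slope at most $1$ almost everywhere. Both spaces are RCD, since $(M,d_0)$ is a Ricci limit. The Sobolev-to-Lipschitz property, used in both directions, gives $d_0=d$. ∎

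**Corollary 7.2.** Fix $\delta'$. For every $\delta>0$ there is $\Lambda$ with the following property. If a flow is $\delta_*$-controlled on $B(x,\Lambda\sqrt t)\times[r^2,t]$ and $\Lambda r\le\sqrt t\le1/\Lambda$, then it is $\delta$-controlled at $(x,t)$.

*Proof.* Rescale a sequence of counterexamples to $t=1$. By Proposition 7.1, the limit is admissible, has $\mathrm{Ric}\ge0$, and has the limit of the spaces as its initial space. That space satisfies $m(B(y,\rho))\ge v\rho^3$ for all $\rho$. By (Q4) the flow extends to a model. This model gives $\delta$-control for large indices, a contradiction. ∎

## 8. Proof of Theorem A

We use the extension scheme of Hochard and Simon–Topping.

**One extension step.** There are $c,\delta_1>0$ with the following property. A flow that is $\delta_1$-controlled on $W\times\{t\}$ extends, on an open subset, to a flow that is $\delta_*$-controlled on $W\times[t,(1+c)t]$.

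Indeed, Hochard's lemma [Ho, ST] modifies a region of bounded geometry at scale $\sqrt t$, within distance $C\sqrt t$ of its boundary, to a complete metric with $|\mathrm{Rm}|\le C/t$. Shi's theorem flows this metric for time $ct$. As $\delta_1\to0$, these flows subconverge near $F(W)$ to complete bounded-curvature flows starting from a slice of a model. By [CZ], such a limit is that model.

**Choice of constants.** Having fixed $\delta_*$ and $\delta_1$, we choose the rest in this order.

1. Take $L,\delta$ from Proposition 4.3 for an accuracy much smaller than $\delta_1$.
2. Choose $\delta'$ so that the bound $\Psi(\delta')$ in (M0) implies both distortion hypotheses of that proposition, at every scale.
3. Take $\Lambda\gg L$ from Corollary 7.2 for accuracy $\delta_1$.
4. Choose $\delta_0\le\delta'$ with $\delta_0\ll\delta_1\Lambda^{-2}$.

**Lemma 8.1.** There is $\Lambda'$ with the following property. Let $r$ be sufficiently small and $r\le\rho\le1/\Lambda$. If every point of $B(p,R+\Lambda'\rho)$ is $\delta_0$-good at scale $r$, there is a flow that is $\delta_*$-controlled on $B(p,R)\times[r^2,\rho^2]$.

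*Proof.* Start from Proposition 5.2 and put $t_j=(1+c)^jr^2$. At each time $t_j$ we obtain $\delta_1$-control on a smaller ball, and then apply the extension step.

If $t_j\ge\Lambda^2r^2$, Corollary 7.2 gives this control.

If $t_j<\Lambda^2r^2$, including $j=0$, take a $\delta_0$-approximation $f$ at $(x,r)$. By (M0) and the control already obtained, Proposition 4.3 applies at scale $\sqrt{t_j}$ to the model, our flow and the map $F\circ f'$. It gives $\delta_1$-control at $(x,t_j)$.

Each step reduces the radius by at most $C(\Lambda,\delta_0)\sqrt{t_j}$. These losses sum to at most $\Lambda'\rho$. ∎

**All points are good at small scales.** Every tangent cone of $X$ is the initial space of a model. Indeed, by (Q3) its cross-section is an Alexandrov sphere of curvature $\ge1$. This is a limit of smooth spheres of curvature $>1$ (see [Ri]). The cones over those spheres are initial spaces of nonnegatively curved expanders [De], and we pass to a limit using (Q4).

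Lemma 8.1 and Corollary 7.2, now with accuracy $\delta_0$, give $\rho_0,\Lambda''>0$ with the following property. If $p$ is not $\delta_0$-good at a scale $\rho\le\rho_0$, then for every sufficiently small $r$, some point of $B(p,\Lambda''\rho)$ is not $\delta_0$-good at scale $r$.

Iterating would give points $p_j$ that are not good at scales $\rho_j$, with $\rho_{j+1}\le\rho_j/2$. They converge to a point $p_\infty$ with $d(p_j,p_\infty)\le2\Lambda''\rho_j$. A subsequence of $(X,d/\rho_j,p_j)$ then converges to a tangent cone at $p_\infty$, with a shifted base point. This is the initial space of a model, a contradiction. Hence every point is $\delta_0$-good at every scale $\le\rho_0$.

**Parts (1) and (4).** Apply Lemma 8.1 with $\rho=1/\Lambda$, $r\to0$ and $R\to\infty$. After rescaling, Proposition 7.1 gives an admissible flow with initial space $X$. Its estimates follow from Lemma 3.1 and (Q4), after decreasing $T$. Proposition 4.2 gives (4).

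**Part (2).** Apply (Q4) to $\tilde g$ starting from times $s\to0$, using volume convergence. This shows that $\tilde g$ is admissible for a short time. Theorem 4.4 gives agreement on that interval. The same argument restarts at any time up to which the flows agree.

**Part (3).** The uniform estimates give subsequential admissible limits. By the uniform distance bounds, each has initial space $X$. In particular $X$ is a manifold. By (2), every such limit is the flow of $X$, so the whole sequence converges. ∎

## 9. Proof of Theorem B

A three-dimensional Alexandrov space of curvature $\ge\kappa$ is RCD$(2\kappa,3)$ [Pe, ZZ]. So part (2) follows from Theorem A after scaling.

In part (1), necessity follows from [DG] and [Si]. For $K\ge0$, sufficiency is Theorem A(1). It remains to recover the sharp bound when $-1\le K<0$.

By (3.1), the flow satisfies $\mathrm{Ric}\ge K(1+tR)-Ct$. Fix a large $\Lambda$. Using the heat semigroup of the fixed metric $g(t)$, put
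$$f_t=|K|\,t\int_0^{\Lambda t}e^{\tau\Delta}R\,d\tau,\qquad\hat g_t=e^{2f_t}g(t).$$
Then $|f_t|+|\nabla f_t|^2\le C_\Lambda t$ and $|\nabla^2f_t|\le C_\Lambda$. Moreover
$$-\Delta f_t=|K|t\,(R-e^{\Lambda t\Delta}R).$$
Lemma 4.1(b) at scale $\sqrt{\Lambda t}$ and the Li–Yau heat kernel bound give $t\,e^{\Lambda t\Delta}|R|\le C\Lambda^{-1/8}$. The conformal change formula yields
$$\mathrm{Ric}(\hat g_t)=\mathrm{Ric}-\nabla^2f_t-(\Delta f_t)g+O(t)\ge(K-C\Lambda^{-1/8})g-\nabla^2f_t+O(t).\tag{9.1}$$

Take $t_j\to0$ and unit vectors $w_j$ minimizing $\mathrm{Ric}(\hat g_{t_j})$. Rescale $t_j$ to $1$ and pass to a limiting model, with a limiting vector $w$. If $\mathrm{Ric}(w,w)>0$ there, then $\mathrm{Ric}(\hat g_{t_j})(w_j,w_j)\to+\infty$.

Otherwise, by the strong maximum principle, the universal cover of the model splits a line in direction $w$. The smooth limit of $f_{t_j}/t_j$ is $|K|\int_0^\Lambda e^{\tau\Delta}R\,d\tau$, which is constant along that line. Thus $\nabla^2f_{t_j}(w_j,w_j)\to0$.

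In either case (9.1) gives
$$\liminf_{t\to0}\ \min\mathrm{Ric}(\hat g_t)\ge K-C\Lambda^{-1/8}.$$
Let $\Lambda\to\infty$ slowly as $t\to0$, and multiply the metrics by constants tending to $1$. The resulting smooth metrics have $\mathrm{Ric}\ge K$ and converge to $X$. ∎

## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).
- [AK] L. Ambrosio, B. Kirchheim, *Rectifiable sets in metric and Banach spaces*, Math. Ann. 318 (2000).
- [BC] R. Bamler, E. Cabezas-Rivas, preprint on smoothing polyhedral spaces (2026), as cited in [FLS].
- [BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).
- [BNS] E. Bruè, A. Naber, D. Semola, *Boundary regularity and stability for spaces with Ricci bounded below*, Invent. Math. 228 (2022).
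- [BPS] E. Bruè, A. Pigati, D. Semola, *Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below*, arXiv:2405.03839.
- [CJN] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).
- [CLL] P.-Y. Chan, L. Lavoyer, M.-C. Lee, *Weak stability of Ricci flow with almost WPIC1 curvature*, arXiv:2611.16910.
- [CN] J. Cheeger, A. Naber, *Lower bounds on Ricci curvature and quantitative behavior of singular sets*, Invent. Math. 191 (2013).
- [CZ] B.-L. Chen, X.-P. Zhu, *Uniqueness of the Ricci flow on complete noncompact manifolds*, J. Differential Geom. 74 (2006).
- [De] A. Deruelle, *Smoothing out positively curved metric cones by Ricci expanders*, Geom. Funct. Anal. 26 (2016).
- [DG] G. De Philippis, N. Gigli, *Non-collapsed spaces with Ricci curvature bounded from below*, J. Éc. polytech. Math. 5 (2018).
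- [EJ] M. Erbar, N. Juillet, *Smoothing and non-smoothing via a flow tangent to the Ricci flow*, J. Math. Pures Appl. 110 (2018).
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [Fl] L. Flower, *On the uniqueness of Ricci flows from certain Alexandrov spaces*, arXiv:2610.03129.
- [FLS] L. Flower, M.-C. Lee, F. Schulze, *Uniqueness of Ricci flows from singular initial data*, arXiv:2611.06814.
- [Gi] N. Gigli, *Nonsmooth differential geometry*, Mem. Amer. Math. Soc. 251 (2018).
- [GM] N. Gigli, C. Mantegazza, *A flow tangent to the Ricci flow via heat kernels and mass transport*, arXiv:1208.5815.
- [Ho] R. Hochard, *Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below*, arXiv:1603.08726.
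- [HP] S. Honda, Y. Peng, *A note on the topological stability theorem from RCD spaces to Riemannian manifolds*, Manuscripta Math. 172 (2023).
- [Ji] R. Jiang, *Cheeger-harmonic functions in metric measure spaces revisited*, J. Funct. Anal. 266 (2014).
- [Ke] C. Ketterer, *Cones over metric measure spaces and the maximal diameter theorem*, J. Math. Pures Appl. 103 (2015).
- [KL] B. Kleiner, J. Lott, *Locally collapsed 3-manifolds*, Astérisque 365 (2014).
- [LaS] U. Lang, V. Schroeder, *Kirszbraun's theorem and metric spaces of bounded curvature*, Geom. Funct. Anal. 7 (1997).
- [LMPS] N. Lebedeva, V. Matveev, A. Petrunin, V. Shevchishin, *Smoothing 3-dimensional polyhedral spaces*, Electron. Res. Announc. Math. Sci. 22 (2015).
- [LyS] A. Lytchak, S. Stadler, *Ricci curvature in dimension 2*, J. Eur. Math. Soc. 25 (2023).
- [Pe] A. Petrunin, *Alexandrov meets Lott–Villani–Sturm*, Münster J. Math. 4 (2011).
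- [Ri] T. Richard, *Canonical smoothing of compact Aleksandrov surfaces via Ricci flow*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
- [Si] M. Simon, *Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below*, J. Reine Angew. Math. 662 (2012).
- [ST] M. Simon, P. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021).
- [ZZ] H.-C. Zhang, X.-P. Zhu, *Ricci curvature on Alexandrov spaces and rigidity theorems*, Comm. Anal. Geom. 18 (2010).
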